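\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The Burgers equation from driven lattice gases on a cylinder]{The stochastic Burgers equation from two-dimensional driven lattice gases on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary exclusion and zero-range processes on the cylinder $\Z\times(\Z/N\Z)$. Jumps along the axis are totally asymmetric, and no rate depends on $N$. We prove that, as $N\to\infty$, the finite-dimensional distributions of the density field converge to those of the stationary energy solution of the one-dimensional stochastic Burgers equation. The time and length scales are explicit multiples of $N^2(\log N)^2$ and $N(\log N)^{4/3}$. The viscosity and noise of the limit are generated by two-dimensional superdiffusion. This identifies the crossover from the $(\log t)^{2/3}$ law to KPZ behavior.
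\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the microscopic origin of the Kardar-Parisi-Zhang (KPZ) equation \cite{KPZ}
\[
\partial_t h=\partial_x^2h-\kappa(\partial_xh)^2+\sqrt2\,\dot W ,\qquad (t,x)\in[0,\infty)\times\R,
\]
and of the stochastic Burgers equation (SBE) for its slope,
\begin{equation}\label{SBE}
\partial_tu=\partial_x^2u-\kappa\,\partial_xu^2+\sqrt2\,\partial_x\dot W .
\end{equation}
Here $\dot W$ is space-time white noise. The nonlinear term can be given a meaning by the Cole-Hopf transformation \cite{BG}, pathwise \cite{Hai}, or through a martingale problem. We use the last notion, the energy solution of \cite{GJ,GuJ}, whose uniqueness was proved in \cite{GP18}.

A particle system converges to \eqref{SBE} only if its nonlinearity is weak on the microscopic scale. In \cite{BG,GJ,GJS} this is arranged by making the asymmetry small. Hayashi \cite{Hay} showed that the jumps may remain totally asymmetric: he considers zero-range processes whose rate $g$ tends to a linear function. His second-order Boltzmann-Gibbs principle needs no spectral gap. It is written in the variables $g(\eta_x)$, which obey an exact integration-by-parts formula; related arguments appear in \cite{GJSi,JM}. In all these derivations the rates are tuned with the scaling parameter.

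For fixed rates, van Beijeren, Kutner and Spohn \cite{BKS} predicted that the diffusivity grows like $t^{1/3}$ in one dimension and like $(\log t)^{2/3}$ in two. For planar exclusion, divergence was proved in \cite{LQSY} and the exponent $2/3$ in \cite{Yau}. Cannizzaro, Moulard and Toninelli \cite{CMT} obtained the sharp constant and a Gaussian scaling limit for the planar SBE, and \cite{CKM} extended the scaling limit to general nonlinearities. Recently Moulard \cite{Mou} proved a superdiffusive invariance principle for exclusion on $\Z^2$. These results concern the whole plane, where the limit is Gaussian.

A cylinder of circumference $N$ is two-dimensional for short times and one-dimensional for long times, so the two predictions must be joined by a crossover. To our knowledge this crossover has not been identified for any driven lattice gas. We show that it is described by \eqref{SBE}, both for exclusion and for zero-range processes with nondecreasing Lipschitz rates. As in \cite{Hay}, the jumps are totally asymmetric and the nonlinearity is weak. Here the weakness comes from averaging over a cross-section, and the rates are fixed.

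The scales can be guessed as follows. The normalized cross-sectional density has coupling constant $\kappa N^{-1/2}$. If its viscosity is $\sigma$, the nonlinearity is felt at length $N\sigma^2$ and time $N^2\sigma^3$. For $\sigma$ of order one this is the time needed to mix across the cylinder, and no one-dimensional limit should be expected. However, the two-dimensional modes raise $\sigma$ to order $(\log N)^{2/3}$, which separates the two times by a factor $(\log N)^2$. A proof must therefore follow the planar renormalization over all scales and keep a non-Gaussian dynamics on top of it.

Our proof has two main parts. The first extends the integration by parts of \cite{Hay} to a second-order Boltzmann-Gibbs principle for fixed rates, valid against polynomials of growing degree. This replaces duality, which general zero-range processes lack. The second builds a corrector on top of the resolvent of \eqref{SBE}. The scale-dependent viscosity, the recursive form of the corrector and the passage through resolvents follow the strategy of \cite{CMT,CKM}, which has its roots in \cite{LY,LQSY,Yau}. We keep only widely separated scales in the corrector, which makes the estimates short. No planar result is used as an input.

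\section{Main results}

\subsection{Stationary energy solution of the SBE}

For a process $u$ such that each $u_t$ is a unit white noise on $\R$, put
\[
\mathcal B^\varepsilon_t(\varphi)=\int_0^t\!\int_\R u_s\big(\varepsilon^{-1}\one_{[x,x+\varepsilon)}\big)^2\varphi'(x)\,dx\,ds .
\]

\begin{definition}
A continuous $\mathcal S'(\R)$-valued process with these marginals is a \emph{stationary energy solution} of \eqref{SBE} if the following hold for all $\varphi\in\mathcal S(\R)$.
\begin{enumerate}
\item For $0<\varepsilon'<\varepsilon<1$, the increment of $\mathcal B^\varepsilon(\varphi)-\mathcal B^{\varepsilon'}(\varphi)$ over $[s,t]$ has second moment at most $C\varepsilon(t-s)\|\varphi'\|_{L^2}^2$. The limit as $\varepsilon\to0$ is denoted by $\mathcal B$.
\item $u_t(\varphi)-u_0(\varphi)-\int_0^tu_s(\varphi'')ds-\kappa\mathcal B_t(\varphi)$ is a continuous martingale with quadratic variation $2t\|\varphi'\|_{L^2}^2$.
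\item The time reversal of $u$ on any bounded interval satisfies (2) with $-\kappa$ in place of $\kappa$.
\end{enumerate}
\end{definition}

Let $\mathcal F$ be the $L^2$ space of white noise. We write $h\in\mathcal F$ as $\sum_n\frac1{n!}\int h_n\,{:}u^{\otimes n}{:}$ and identify the symmetric kernel $h_n$ with its Fourier transform. Then $\|h\|^2=\sum_n\frac1{n!}\int|h_n|^2dp$, where each one-dimensional Lebesgue measure is divided by $2\pi$. Set $\|h\|_\pm=\|(1+|p|^2)^{\pm1/2}h\|$ and $\mathcal L=-|p|^2+\mathcal A_++\mathcal A_-$, where
\begin{equation}\label{Apm}
\mathcal A_+h(p)=2\ii\kappa\sum_{i<j}(p_i+p_j)\,h(p^{ij}),\qquad
\mathcal A_-h(p)=\ii\kappa\sum_jp_j\int h(q,p_j-q,p_{\setminus j})\,dq .
\end{equation}
Here $p^{ij}$ is obtained from $p$ by replacing the two entries $p_i,p_j$ by their sum, and $p_{\setminus j}$ by deleting $p_j$. Note that $\mathcal A_-=-\mathcal A_+^*$. We rely on the following known facts \cite{GJ,GuJ,GP18,GP20}.

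\begin{proposition}\label{known}
The stationary energy solution exists and is unique in law. It is a Markov process and is the derivative of the Cole-Hopf solution. For every polynomial cylinder function $h$,
\[
E\Big|\int_0^th(u_s)ds\Big|^2\le C(t+t^2)\|h\|_-^2,
\]
so the time integral extends to all $h$ with $\|h\|_-<\infty$. With this extension, $h(u_t)-h(u_0)-\int_0^t\mathcal Lh(u_s)ds$ is a martingale for every polynomial cylinder function $h$.
\end{proposition}

Let $\mathcal P_t$ be the semigroup of $u$ on $\mathcal F$, which is strongly continuous, and let $R=\int_0^\infty e^{-t}\mathcal P_t\,dt$. Taking conditional expectations and Laplace transforms in Proposition \ref{known} gives
\begin{equation}\label{Rfacts}
\|Rh\|\le C\|h\|_-,\qquad R(1-\mathcal L)w=w .
\end{equation}
By density and \eqref{sector} below, the second identity holds for every $w$ of finite degree with $\|w\|_+<\infty$.

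\subsection{Model and result}

Let $G=\Z\times(\Z/N\Z)$ and fix $a>0$. Put $\mathsf p(e_1)=1$, $\mathsf p(\pm e_2)=a$, and $\mathsf p=0$ otherwise. We study the process $\eta(t)$ with generator
\[
Lf(\eta)=\sum_{x,x'\in G}\mathsf p(x'-x)\,b(\eta_x,\eta_{x'})\big(f(\eta^{x,x'})-f(\eta)\big),
\]
where $\eta^{x,x'}$ is the result of moving one particle from $x$ to $x'$.

\begin{assumption}\label{ass}
One of the following holds.
\begin{itemize}
\item[(EX)] $\eta_x\in\{0,1\}$, $b(m,m')=m(1-m')$, and $\rho\in(0,1)$.
\item[(ZR)] $\eta_x\in\{0,1,2,\dots\}$ and $b(m,m')=g(m)$, where $g(0)=0<g(1)$ and $0\le g(m+1)-g(m)\le C$. The density is $\rho>0$.
\end{itemize}
\end{assumption}

Let $\nu$ be the invariant product measure of density $\rho$. Write $E$ for its expectation, $\chi$ for the variance of $\eta_0$, and $\Phi=\Phi(\rho)=E[b(\eta_0,\eta_{e_1})]$ for the flux. In case (EX), $\nu$ is Bernoulli. In case (ZR) its marginal is $\nu(m)\propto\Phi^m/(g(1)\cdots g(m))$, which has an exponential moment. In both cases $L$ generates a contraction semigroup on $L^2(\nu)$, and bounded local functions form a core for $L$ and for its adjoint, which has the reversed jumps \cite{Lig,And,Set}. The process starts from $\nu$.

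Assume $\Phi''(\rho)\neq0$ and define
\[
\kappa=\frac{\sqrt\chi\,\Phi''(\rho)}2,\qquad \sigma_\perp=\frac{a\Phi}\chi,\qquad c_*=\frac{3\kappa^2}{4\pi\sqrt{\sigma_\perp}},
\]
\[
\sigma_N=(c_*\log N)^{2/3},\qquad \ell=N\sigma_N^2,\qquad \tau=N^2\sigma_N^3 .
\]
With $\omega_x=(\eta_x-\rho)/\sqrt\chi$, the density fluctuation field is
\[
X^N_t(\varphi)=\frac1{\sqrt{N\ell}}\sum_{x\in G}\omega_x(\tau t)\,\varphi\Big(\frac{x_1-\Phi'(\rho)\tau t}{\ell}\Big),\qquad\varphi\in\mathcal S(\R).
\]

\begin{theorem}\label{main}
Suppose that Assumption \ref{ass} holds and $\Phi''(\rho)\ne0$. For all $t_1,\dots,t_m\ge0$ and $\varphi_1,\dots,\varphi_m\in\mathcal S(\R)$, the vector $(X^N_{t_j}(\varphi_j))_{j\le m}$ converges in law as $N\to\infty$ to $(u_{t_j}(\varphi_j))_{j\le m}$, where $u$ is the stationary energy solution of \eqref{SBE}.
\end{theorem}

The microscopic diffusivity along the axis does not enter $\sigma_N$. We do not prove tightness in path space, and the theorem makes no claim about $t\to\infty$ at fixed $N$.

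\subsection{Multi-lane TASEP and \texorpdfstring{$q$}{q}-TASEP}

Case (EX) is the $N$-lane TASEP with symmetric lane changes. The theorem applies at every density, with $\kappa^2=\rho(1-\rho)$ and $\sigma_\perp=a$. For $g(m)=1-q^m$, the rate of the gap process of $q$-TASEP, one has $\rho=\sum_{j\ge0}\Phi q^j/(1-\Phi q^j)$. This is increasing in $\Phi$ with positive second derivative, so $\Phi''<0$. The theorem thus applies at every density for each fixed $q\in[0,1)$, whereas \cite{Hay} lets $q\to1$ on a single lane.

By \cite{BQS}, the two-point function of $u$ at time lag $t$ is a probability measure $\Sigma_t$, whose second moment is of order $t^{4/3}$ for large $t$.

\begin{corollary}\label{cor}
In case (EX), let $Y(t)$ be the first coordinate of a second-class particle started at the origin. Then $(Y(\tau t)-\Phi'(\rho)\tau t)/\ell$ converges in law to $\Sigma_t$.
\end{corollary}

\section{Proof outline}

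Throughout, $N$ is large and
\[
\lambda=\tau^{-1},\qquad H=\log N,\qquad K=\lceil(\log H)^5\rceil,\qquad\delta=e^{-K}.
\]
Thus $\delta$ is smaller than any power of $1/H$ and larger than any power of $1/N$. We write $A\lesssim B$ for $A\le CK^CB$, with $C$ independent of $N$. All degrees $n$ in Sections \ref{sec:BG}, \ref{sec:corr} and \ref{sec:transfer} are at most $3K$, so powers of $n$ are absorbed in $\lesssim$. Powers of $n!$ are not.

For a bounded local function $f$, put $\|f\|_1^2=\lambda\|f\|^2-\langle f,Lf\rangle$ in $L^2(\nu)$. The second term is comparable to the sum over bonds of $\mathcal E_{xx'}(f)=E[b(\eta_x,\eta_{x'})(f(\eta^{x,x'})-f)^2]$.

To pass to the moving frame, let $\theta f(\eta)=f(\eta_{\cdot-e_1})$. This unitary operator commutes with $e^{tL}$ and has no eigenvalue $-1$, since $\nu$ is mixing. Its principal logarithm $T$ is therefore real, bounded and skew-adjoint. We set $\mathcal L_N=L-\Phi'T$.

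A \emph{kernel} of degree $n$ is a function $\phi$ on $G^n$, with norm $\|\phi\|^2=\frac1{n!}\sum|\phi|^2$. The same normalization is used on subsets of $G^n$. The dual variables are $k_i=(\xi_i,\zeta_i)\in[-\pi,\pi)^2$ with $\zeta_i\in\frac{2\pi}N\Z$, and $dk_i$ is the Haar probability measure. We identify kernels with their Fourier transforms and put
\[
\|\phi\|_{\pm1}=\|(\lambda+|k|^2)^{\pm1/2}\phi\|,\qquad\|\phi\|_\parallel=\||\xi|\phi\|,
\]
where $|k|^2=\sum_i|k_i|^2$ and likewise for $\xi,\zeta$. Thus $\|\phi\|_1^2\asymp\lambda\|\phi\|^2+\|\nabla\phi\|^2$. A sum of real symmetric kernels of degrees at most $2K$ is \emph{admissible} if it is supported in $\{\max_i|k_i|\le2\delta\}$.

Let $G^n_{\ne}$ be the set of tuples with distinct entries, and write $\omega_y=\prod_i\omega_{y_i}$ and $\check\phi(x,y)=\phi(x,x,y)$. Let $Q=\omega^2-E[\omega^3]\,\omega-1$ be the second orthogonal polynomial of one site. It vanishes in case (EX). For symmetric $\phi$ of degree $n$, define
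\[
I(\phi)=\frac1{n!}\sum_{y\in G^n_{\ne}}\phi(y)\omega_y,\qquad
F(\phi)=I(\phi)+\frac1{2(n-2)!}\sum_{(z,y)\in G^{n-1}_{\ne}}\check\phi(z,y)\,Q_z\,\omega_y .
\]
Terms containing the factorial of a negative integer are absent. Both maps are extended linearly over degrees, and $I$ is a contraction into $L^2(\nu)$.

Define $A_\pm$ on admissible kernels by \eqref{Apm}, with $k$ in place of $p$ and with the prefactors $p_i+p_j$ and $p_j$ replaced by the first coordinates of $k_i+k_j$ and $k_j$. Let $\partial$ be the multiplier $\ii\xi$ in the variable $x$. For $\phi$ of degree $n$ and symmetric $U$, we then have
\begin{equation}\label{Areal}
\begin{aligned}
\langle U,A_+\phi\rangle&=\frac\kappa{(n-1)!}\sum_{x,y}U(x,x,y)\,\partial\phi(x,y),\\
\langle U,A_-\phi\rangle&=\frac\kappa{(n-2)!}\sum_{x,y}U(x,y)\,\partial\check\phi(x,y).
\end{aligned}
\end{equation}
The first step compares the particle system with the operator
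\[
\mathcal G=-\sigma_\perp|\zeta|^2+A_++A_- .
\]

\begin{proposition}\label{transfer}
For each bounded local $f$ there are symmetric kernels $f_\bullet=(f_n)_{n\le2K+1}$ with $\|f_\bullet\|_1\lesssim\|f\|_1$ such that, for all admissible $\phi$,
\begin{align}
|\langle f,F(\phi)\rangle-\langle f_\bullet,\phi\rangle|&\lesssim\delta H\,\|f\|_1\|\phi\|,\label{tr1}\\
|\langle\mathcal L_N^*f,F(\phi)\rangle-\langle f_\bullet,\mathcal G\phi\rangle|&\lesssim\|f\|_1\big(\|\phi\|_\parallel+\delta H\|\phi\|_1\big).\label{tr2}
\end{align}
\end{proposition}

The error $\|\phi\|_\parallel$ has the size of a bounded change of viscosity along the axis. We can afford it because $\sigma_N\to\infty$. The proof is postponed to Section \ref{sec:transfer}, and its main input is Theorem \ref{BG2}.

Let $\Pi$ be the projection onto $\{\max_i|k_i|\le1/N\}$. On this set all $\zeta_i$ vanish, and we call it the one-dimensional sector. Define a contraction $\jmath$ from $\mathcal F$ into this sector by
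\[
(\jmath h)_n(k)=(N\ell)^{n/2}h_n(\ell\xi)\,\one\{\max_i|k_i|\le1/N\}.
\]
It cuts macroscopic frequencies at $\Lambda=\ell/N=\sigma_N^2$. Let $\mathcal F_0$ be the dense set of real $h\in\mathcal F$ with finitely many nonzero kernels, each of compact support in $p$. The second step, carried out in Section \ref{sec:corr}, solves the resolvent equation for $\mathcal G$.

\begin{proposition}\label{corrector}
For each $h\in\mathcal F_0$ there are admissible $v=v^N$ such that $\|v-\jmath Rh\|\to0$, $\|v\|_1\lesssim H\sqrt\lambda$, and
\[
\|v\|_\parallel+\|(\lambda-\mathcal G)v-\lambda\jmath h\|_{-1}\lesssim H^{-1/12}\sqrt\lambda .
\]
The implicit constants may depend on $h$.
\end{proposition}

In Section \ref{sec:limit} we combine the two propositions and prove Theorem \ref{main}.

\section{The second-order Boltzmann-Gibbs principle}\label{sec:BG}

Fix a bounded local $f$. For two kernels, $U\approx U'$ means $\|U-U'\|\lesssim\|f\|_1$. In case (ZR), let $D_xf=f(\eta+\one_x)-f(\eta)$ and $\overline W=g(\eta)-\Phi$. For $x\in G$ and distinct sites $z,y_1,y_2,\dots$, which may include $x$, put
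\[
d(x;y)=\Phi E[D_xf\,\omega_y],\qquad d^Q(x;z,y)=\Phi E[D_xf\,Q_z\omega_y],\qquad f^Q(z,y)=E[fQ_z\omega_y].
\]

\begin{theorem}[Second-order Boltzmann-Gibbs principle]\label{BG2}
For $n\le2K+1$, the function $y\mapsto E[f\omega_y]$ on $G^n_{\ne}$ has a symmetric extension $f_n$ to $G^n$ with $\|f_n\|_1\lesssim\|f\|_1$. In case (ZR), for $1\le n\le2K$, we also have
\begin{equation}\label{BG}
d(x;y)\approx\sqrt\chi\,\big(\Phi'f_n(x,y)+\kappa f_{n+1}(x,x,y)\big)\quad\text{on }G\times G^{n-1}_{\ne},
\end{equation}
and $\|f^Q\|+\|d^Q\|\lesssim\sqrt H\|f\|_1$ in each degree at most $2K$.
\end{theorem}

\subsection{Preliminaries}

Let $\Delta\subset G^n$ be the set of tuples having two entries at distance at most one.

\begin{lemma}[Traces]\label{trace}
For any kernel $U$,
\[
\|U\one_\Delta\|\lesssim\sqrt H\|U\|_1,\qquad\|U(x,x,x,y)\|\lesssim\|U\|_1 .
\]
If $U$ is supported in $\{\max_i|k_i|\le4\delta\}$, then $\|U\one_\Delta\|\lesssim\delta\|U\|$. In particular, for admissible $\phi$,
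\begin{equation}\label{smalltr}
\|(\nabla\phi)\one_\Delta\|+\|\nabla\check\phi\|+\|\check\phi\one_\Delta\|\lesssim\delta\sqrt H\|\phi\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Restricting to $\{x_i=x_j+z\}$ amounts to integrating over one relative frequency, against a phase. Since $(N\sqrt\lambda)^{-1}=c_*H$,
\begin{equation}\label{green}
\int\frac{dq}{\lambda+|q|^2}\le\frac1N\sum_\zeta\frac1{2\sqrt{\lambda+\zeta^2}}\le CH .
\end{equation}
Also $\iint(\lambda+|q|^2+|q'|^2)^{-1}dq\,dq'\le\big(\int(\lambda+|q|^2)^{-1/2}dq\big)^2\le C$, and the ball of radius $4\delta$ has measure at most $C\delta^2$. The three bounds follow by Cauchy-Schwarz. For \eqref{smalltr}, apply the third bound to $\nabla\phi$ and to $\check\phi$, and the first to $\phi$.
\end{proof}

Next we remove the constraint that sites be distinct, in the spirit of \cite{LQSY}. For $U$ on $G^n_{\ne}$, let $\mathcal S(U)^2=\sum_\beta\|U\circ s_\beta-U\|^2$, where $s_\beta$ interchanges the two endpoints of the bond $\beta$ in every entry of a tuple.

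\begin{lemma}[Extension]\label{ext}
There is a linear extension $U\mapsto\widetilde U$ from $G^n_{\ne}$ to $G^n$ which commutes with permutations of the variables and satisfies $\|\widetilde U\|\lesssim\|U\|$ and $\|\nabla\widetilde U\|\lesssim\mathcal S(U)$. Moreover, every kernel $U$ on $G^n$ satisfies
\begin{equation}\label{poinc}
\|U\|\lesssim\|U\one_{G^n_{\ne}}\|+\|\nabla U\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be independent and uniform on $\{e_1,2e_1,\dots,5n^2e_1\}$. Given $x,x'\in G^n$, with probability at least $1/2$ the sites $x_i+\alpha_i$ are distinct and avoid all entries of $x$ and $x'$. Comparing $U(x)$ with $U(x+\alpha)$ on this event and summing over $x$ gives \eqref{poinc}.

We claim that, whenever $\max_i|z_i|\lesssim1$,
\begin{equation}\label{move}
\frac1{n!}\sum_x|U(x+z)-U(x)|^2\,\one\{x,\,x+z\in G^n_{\ne}\}\lesssim\mathcal S(U)^2 .
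\end{equation}
Suppose first that only $z_i$ is nonzero. Then $x+z$ is obtained by transposing the sites $x_i$ and $x_i+z_i$. This transposition is a product of at most $C|z_i|$ maps $s_\beta$, each a bijection of $G^n_{\ne}$. As the site $x_i$ varies, each bond is used at most $C|z_i|$ times, so Cauchy-Schwarz gives \eqref{move}. For general $z$, join both $x$ and $x'=x+z$ to $x+\alpha$ by changing one entry at a time. On the event above, all intermediate tuples lie in $G^n_{\ne}$. Sum over $x$ for fixed $\alpha$, use the first case, and average over $\alpha$.

For $x\notin G^n_{\ne}$, let $\widetilde U(x)$ be the mean of $U(x+\alpha)$ conditioned on $x+\alpha\in G^n_{\ne}$. Every value $\widetilde U(x)$ is then an average of values $U(x+z)$, with weights dominated by the unit mass at $0$ plus twice the law of $\alpha$. Jensen's inequality bounds $\|\widetilde U\|$, and together with \eqref{move} it bounds $\|\nabla\widetilde U\|$.
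\end{proof}

\begin{lemma}[Integration by parts]\label{IBP}
\textup{(i)} If $\psi(\eta_x,\eta_{x'})$ is antisymmetric and of polynomial growth, and $\{x,x'\}$ is a bond, then
\[
\big\|E[f\psi\mid\eta_z,\ z\ne x,x']\big\|^2\le C_\psi\,\mathcal E_{xx'}(f).
\]
\textup{(ii)} In case (ZR), $\mathcal E_{xx'}(f)=\Phi\|D_{x'}f-D_xf\|^2$. For a centered one-site function $\psi$ of polynomial growth, put $\mathsf J\psi(m)=\nu(m)^{-1}\sum_{j>m}\nu(j)\psi(j)$. Then $\mathsf J\psi$ has polynomial growth, and for local $f$ of polynomial growth,
\begin{equation}\label{ibp}
E[f\,\overline W_x]=\Phi E[D_xf],\qquad E[f\psi(\eta_x)]=E[D_xf\;\mathsf J\psi(\eta_x)] .
\end{equation}
In particular, $\mathsf J\psi$ is centered if $\psi\perp\omega$.
\end{lemma}

\begin{proof}
(i) Fix the other sites and the sum $s=\eta_x+\eta_{x'}$. The conditional law $r$ of $\eta_x$ is symmetric about $s/2$. It is also unimodal, because $g$ is nondecreasing. Hence $\sum_mr(m)\psi(m)=0$, and
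\[
\sum_mr(m)\psi(m)f(m)=\sum_{m\ge1}\big(f(m)-f(m-1)\big)\sum_{j\ge m}r(j)\psi(j).
\]
The inner sum also equals $-\sum_{j<m}r(j)\psi(j)$. Using the tail away from the mode, its modulus is at most $C(1+s)^Cr(m)$. Nonzero jump rates are bounded below and $s$ has all moments, so averaging over $s$ and applying Cauchy-Schwarz proves (i).

(ii) The formula for $\mathcal E_{xx'}$ and the first identity follow from $g(m+1)\nu(m+1)=\Phi\nu(m)$. The second identity is summation by parts. The growth bound holds because $\nu(m+1)/\nu(m)$ is eventually bounded away from $1$. For the last claim take $f=\eta_x$.
\end{proof}

\subsection{Proof of Theorem \ref{BG2}}

Let $\boldsymbol\psi=(\psi_1,\dots,\psi_n)$ be a list of centered one-site functions of polynomial growth. We take them from a fixed finite set, and all but at most three are equal to $\omega$. Put $f^{\boldsymbol\psi}(y)=E[f\prod_i\psi_i(\eta_{y_i})]$ on $G^n_{\ne}$. This value depends only on the Hoeffding component of $f$ indexed by the set $\{y_1,\dots,y_n\}$. These components are orthogonal, so
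\begin{equation}\label{bessel}
\|f^{\boldsymbol\psi}\|\le C\|f\| .
\end{equation}

The difference $f^{\boldsymbol\psi}(s_\beta y)-f^{\boldsymbol\psi}(y)$ vanishes unless one or two entries of $y$ lie on $\beta$. In that case it is the expectation of $f$ times an antisymmetric function on $\beta$ times a product over the other entries. Apply \eqref{bessel} to the conditional expectation in Lemma \ref{IBP}(i) and sum over $\beta$. This gives $\mathcal S(f^{\boldsymbol\psi})\lesssim\|f\|_1$. We extend $f^{\boldsymbol\psi}$ by Lemma \ref{ext} and keep its name, so that
\begin{equation}\label{H1}
\|f^{\boldsymbol\psi}\|_1\lesssim\|f\|_1 .
\end{equation}
The choice $\boldsymbol\psi=(\omega,\dots,\omega)$ defines $f_n$ and proves the first assertion.

Now assume (ZR). Let $d^{\boldsymbol\psi}(x;y)=\Phi E[D_xf\prod_i\psi_i(\eta_{y_i})]$ on $G\times G^n_{\ne}$. By \eqref{bessel} applied to $D_{x'}f-D_xf$, its gradient in $x$ has norm $\lesssim\|f\|_1$. By \eqref{ibp}, it equals $f^{(\overline W,\boldsymbol\psi)}(x,y)$ unless $x$ is an entry of $y$. From any $x$, a site outside $y$ is reached in at most $n$ steps in direction $e_1$. Therefore
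\begin{equation}\label{dW}
d^{\boldsymbol\psi}\approx f^{(\overline W,\boldsymbol\psi)}\quad\text{on }G\times G^n_{\ne}.
\end{equation}

If $\psi\perp\omega$ is centered, the second identity in \eqref{ibp} gives $f^{(\psi,\boldsymbol\psi)}(x,y)=\Phi^{-1}d^{(\mathsf J\psi,\boldsymbol\psi)}(x;x,y)$ on distinct tuples. Combining this with \eqref{dW}, \eqref{H1} and \eqref{poinc}, we obtain on all tuples
\begin{equation}\label{key}
f^{(\psi,\boldsymbol\psi)}(x,y)\approx\Phi^{-1}f^{(\overline W,\mathsf J\psi,\boldsymbol\psi)}(x,x,y).
\end{equation}
Thus a one-site function orthogonal to the density can be replaced by a product of two centered functions. With $\psi=Q$, the bounds on $f^Q$ and $d^Q$ follow from \eqref{key}, \eqref{dW} and Lemma \ref{trace}.

In the rest of the proof we omit trailing labels $\omega$. If $\psi\perp\omega$, then \eqref{key} turns $f^{(\psi,\psi')}(x,x,y)$ into a triple trace, which is $\approx0$ by Lemma \ref{trace}. By linearity and permutation of labels, any centered $\psi,\psi'$ satisfy
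\begin{equation}\label{pair}
f^{(\psi,\psi')}(x,x,y)\approx E[\psi\omega]\,E[\psi'\omega]\,f_{n+1}(x,x,y).
\end{equation}
Since $\Phi'=\Phi/\chi$ and $E[\overline W\omega]=\Phi/\sqrt\chi$, we can write $\overline W=\sqrt\chi\,\Phi'\omega+V$ with $V\perp\omega$. Then \eqref{dW}, \eqref{key} and \eqref{pair} give
\[
d(x;y)\approx\sqrt\chi\,\Phi'f_n(x,y)+\chi^{-1/2}E[\omega\,\mathsf JV]\,f_{n+1}(x,x,y).
\]
It remains to compute the constant. Put $c=\chi^{-1/2}-E[\omega^3]$. Direct computation and differentiation of $\Phi'=\Phi/\chi$, using $\chi'=\sqrt\chi\,E[\omega^3]$, give
\begin{equation}\label{DQ}
\sqrt\chi\,D_xQ_x=2\omega_x+c,\qquad\kappa=c\,\Phi'/2 .
\end{equation}
Evaluating $E[VQ]=E[\overline WQ]$ by the two identities in \eqref{ibp} yields $2E[\omega\,\mathsf JV]=c\,\Phi$. Hence $\chi^{-1/2}E[\omega\,\mathsf JV]=\sqrt\chi\,\kappa$, which proves \eqref{BG}. \qed

\section{Construction of the corrector}\label{sec:corr}

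\subsection{One-dimensional part}

Let $w$ have degree $n\ge1$. Apply Cauchy-Schwarz to the sum defining $\mathcal A_+w$, with weights $n^{-1}+p_i^2+p_j^2$. Their total is at most $n(1+|p|^2)$, so
\begin{equation}\label{sector}
\|\mathcal A_+w\|_-^2\le Cn\,\||p|w\|^2\int\frac{dq}{n^{-1}+q^2}\le Cn^{3/2}\|w\|_+^2 .
\end{equation}
By duality the same bound holds for $\mathcal A_-$.

Let $\Pi_N$ be the projection in $\mathcal F$ onto degrees at most $K$ and frequencies $\max_i|p_i|\le\Lambda$. Fix $h\in\mathcal F_0$, so that $\Pi_Nh=h$ for large $N$. On the range of $\Pi_N$, the operator $\Pi_N(\mathcal A_++\mathcal A_-)$ is bounded and skew-adjoint. There is therefore a unique $w=w^N$ in this range with $\Pi_N(1-\mathcal L)w=h$.

\begin{lemma}\label{oneD}
There is $\varepsilon>0$ such that $\sum_ne^{2\varepsilon n^{1/4}}\|w_n\|_+^2\le C$ uniformly in $N$. Moreover $w^N\to Rh$ in $\mathcal F$.
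\end{lemma}

\begin{proof}
We use a weighted estimate of the kind in \cite{LY,GP20}. Put $t_n=e^{\varepsilon n^{1/4}}$ and test the equation with $\sum_nt_n^2w_n$:
\[
\sum_nt_n^2\|w_n\|_+^2=\sum_nt_n^2\langle h_n,w_n\rangle+\sum_{n\ge1}(t_{n+1}^2-t_n^2)\langle\mathcal A_+w_n,w_{n+1}\rangle .
\]
We have $t_{n+1}^2-t_n^2\le C\varepsilon n^{-3/4}t_nt_{n+1}$. By \eqref{sector}, the last sum is absorbed on the left when $\varepsilon$ is small. This proves the bound.

The residual $(1-\mathcal L)w-h$ equals $-(1-\Pi_N)(\mathcal A_++\mathcal A_-)w$. Its part of degree $K+1$ tends to zero in $\|\cdot\|_-$, by \eqref{sector} and the bound just proved. The remaining part has a frequency larger than $\Lambda$. For $\mathcal A_+w_n$, Cauchy-Schwarz then produces the factor $\int(\Lambda^2+q^2)^{-1}dq$. For $\mathcal A_-w_n$ the large frequency is the merged one, $p_j$, and it produces $\int(q^2+(p_j-q)^2)^{-1}dq$. In both cases the squared norm is at most $Cn^C\Lambda^{-1}\|w_n\|_+^2$. The residual thus tends to zero in $\|\cdot\|_-$, and \eqref{Rfacts} completes the proof.
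\end{proof}

\subsection{Two-dimensional part}

For a tuple of frequencies $k$, set
\[
\mu(k)=\max\{1/N,|k_1|,|k_2|,\dots\},\qquad s(k)=\log(1/\mu(k)).
\]
For $0<r<1$, and for $q=(\xi_q,\zeta_q)$ with $|q|\le\delta$, set
\[
\sigma(r)=\big(c_*\log(1/r)\big)^{2/3},\qquad\gamma(q)=2\sigma(|q|)\,\xi_q^2+2\sigma_\perp\zeta_q^2 .
\]
Thus $\sigma(1/N)=\sigma_N$ and $\gamma(q)\ge|q|^2/C$. We call $(i,j)$ a \emph{leading pair} of $k$ if $q=(k_i-k_j)/2$ satisfies
\[
\mu(k^{ij})/\delta\le|q|\le\delta ,
\]
where $k_i+k_j$ is computed in $\R^2$. Then $|k_i|$ and $|k_j|$ equal $|q|(1+O(\delta))$, and all other entries are at most $\delta|q|$. In particular, a tuple has at most one leading pair, and $\mu(k)\ge|q|$.

Let $A_+^\sharp$ be the part of $A_+$ in which only the term of the leading pair is kept, and put
\[
B\phi=\gamma(q)^{-1}A_+^\sharp\phi .
\]
The operator $B$ raises the degree by one, and preserves reality, symmetry and the support condition of admissible kernels.

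\begin{lemma}\label{cascade}
For admissible $\phi$,
\begin{gather}
\|s^{1/4}B\phi\|_\parallel^2\le\tfrac34\|s^{1/4}\phi\|_\parallel^2,\qquad
\|B\phi\|_1\lesssim\sqrt H\|\phi\|_\parallel,\qquad
\|B\phi\|\lesssim\delta N\|\phi\|_\parallel,\label{c1}\\
\big\|\big(\lambda+\sigma_\perp|\zeta|^2+\sigma(\mu)|\xi|^2\big)B\phi-A_+^\sharp\phi\big\|_{-1}\lesssim\|\phi\|_\parallel,\label{c2}\\
\big\|A_-B\phi+\sigma(\mu)|\xi|^2\phi\big\|_{-1}\lesssim\|\phi\|_\parallel,\label{c3}\\
\|(1-\Pi)(A_+-A_+^\sharp)\phi\|_{-1}\lesssim\|\phi\|_\parallel,\qquad
\|A_+\phi\|_{-1}+\|A_+^\sharp\phi\|_{-1}\lesssim\sqrt H\|\phi\|_\parallel .\label{c4}
\end{gather}
\end{lemma}

\begin{proof}
Fix $k$ and split one of its entries into a leading pair. Write $\int'dq$ for the integral over the relative frequency. It runs over the annulus $\mu(k)/\delta\le|q|\le\delta$, with $\zeta_q$ in a shifted copy of $\frac{2\pi}N\Z$. We first show that
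\begin{equation}\label{flow}
2\kappa^2\int'\frac{dq}{\gamma(q)}=\sigma(\mu(k))+O(K),\qquad
2\kappa^2\int'\frac{2\xi_q^2\sqrt{\log(1/|q|)}}{\gamma(q)^2}\,dq\le\frac23\sqrt{s(k)}+o(1).
\end{equation}
If the annulus is empty, then $\mu(k)>\delta^2$ and both statements hold. Otherwise put $r_0=\mu(k)/\delta$. For fixed $\xi_q$, each integrand, extended by zero, has total variation in $\zeta_q$ at most $H^C(r_0^2+\xi_q^2)^{-1}$. Replacing the sum over $\zeta_q$ by an integral thus costs at most $H^C/(Nr_0)\le H^C\delta$. In polar coordinates we use
\[
\int_0^{2\pi}\frac{d\vartheta}{\alpha\cos^2\vartheta+\beta\sin^2\vartheta}=\frac{2\pi}{\sqrt{\alpha\beta}}
\]
and its derivative in $\alpha$. With $t=\log(1/|q|)$, the two expressions in \eqref{flow} become
\[
\int_K^{s(k)-K}\frac{\kappa^2\,dt}{2\pi\sqrt{\sigma_\perp}\,(c_*t)^{1/3}}=\Big[(c_*t)^{2/3}\Big]_K^{s(k)-K}
\qquad\text{and}\qquad
\int_K^{s(k)-K}\frac{\sqrt t}{3t}\,dt .
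\]
This proves \eqref{flow}, and it is the step that determines $c_*$.

Since the leading pair is unique, for a symmetric multiplier $m$ and $\phi$ of degree $n$ we have
\[
\|mB\phi\|^2=\frac1{n!}\int|\phi(k)|^2\sum_j\xi_j^2\;2\kappa^2\!\int'\frac{m^2}{\gamma(q)^2}\,dq\;dk ,
\]
where $m$ is evaluated after splitting $k_j$. At that tuple, $s\le\log(1/|q|)$ and $|\xi|^2=2\xi_q^2+O(K\delta^2|q|^2)$. The first bound in \eqref{c1} now follows from \eqref{flow}, because $s\ge1$ on the support of $\phi$. The other two follow from $\int'|q|^{-2}dq\le CH$ and $\int'|q|^{-4}dq\le C\delta^2N^2$.

On the support of $B\phi$, the multiplier in \eqref{c2} differs from $\gamma(q)$ by $O(\delta H|q|^2)$. The left side of \eqref{c2} is therefore $\lesssim\delta H\|B\phi\|_1\lesssim\|\phi\|_\parallel$.

For \eqref{c3}, split the integral in $A_-B\phi(k)$ according to whether the two merged entries form the leading pair. If they do, the contribution is exactly
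\[
-\sum_j\xi_j^2\,\phi(k)\;2\kappa^2\int'\frac{dq}{\gamma(q)} .
\]
By \eqref{flow} this is $-(\sigma(\mu)+O(K))|\xi|^2\phi$, and $\||\xi|^2\phi\|_{-1}\le\|\phi\|_\parallel$. If they do not, one member of the leading pair survives in $k$, so $|q|/2\le\mu(k)\le2|q|$. One of the merged entries is then at most $2\delta\mu(k)$. As $\delta\mu(k)\ge1/(2N)$, the integration variable lies in a set of measure at most $C\delta^2\mu(k)^2$. Since $\xi_j^2\le\lambda+|k|^2$, Cauchy-Schwarz bounds this contribution in $\|\cdot\|_{-1}$ by $\lesssim\delta\|B\phi\|_1\lesssim\|\phi\|_\parallel$.

For \eqref{c4}, treat each pair $(i,j)$ separately and write $\mu=\mu(k^{ij})$. Outside the one-dimensional sector, $|k|^2\ge(|k_i|^2+\mu^2)/C$. If the pair is not leading, then $|k_i|\le2\mu/\delta$ or $|k_i|\ge\delta/2$. Since $\mu\ge1/N$, the integral of $(|k_i|^2+\mu^2)^{-1}$ over these two regions is at most $CK$. This proves the first bound. The second follows in the same way from \eqref{green}.
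\end{proof}

\subsection{Proof of Proposition \ref{corrector}}

Define
\[
v^0=\jmath w^N,\qquad v^{j+1}=Bv^j,\qquad v=\sum_{j=0}^Kv^j .
\]
This kernel is admissible. Since $\ell^{-2}=\lambda/\sigma_N$, Lemma \ref{oneD} gives $\|v^0\|_\parallel^2\le C\lambda H^{-2/3}$. We have $s=H$ on the support of $v^0$, so \eqref{c1} yields
\begin{equation}\label{geom}
\|v^j\|_\parallel^2\le C(3/4)^jH^{-1/6}\lambda .
\end{equation}
The bounds on $\|v\|_\parallel$ and $\|v\|_1$ follow from this and \eqref{c1}. Also $\|v-v^0\|\lesssim\delta N\sqrt\lambda\to0$, so $\|v-\jmath Rh\|\to0$ by Lemma \ref{oneD}.

Note that $\Pi A_+^\sharp=0$, and that $\Pi A_+v^j=0$ for $j\ge1$. Apply \eqref{c2} and \eqref{c3} to $v^0,\dots,v^{K-1}$, and the first bound of \eqref{c4} to $v^0,\dots,v^K$. The sum telescopes, and we get
\[
(\lambda-\mathcal G)v=\big(\lambda+\sigma_N|\xi|^2-\Pi A_+-A_-\big)v^0-\big(\sigma(\mu)|\xi|^2+A_+^\sharp\big)v^K+e,
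\]
with $\|e\|_{-1}\lesssim\sum_j\|v^j\|_\parallel\lesssim H^{-1/12}\sqrt\lambda$. The term with $v^K$ has $\|\cdot\|_{-1}$ norm $\lesssim H(3/4)^{K/2}\sqrt\lambda$, which is negligible.

In $(1-\Pi)A_-v^0$ the merged frequency exceeds $1/N$, so $|\xi|^2\ge N^{-2}/2$ before merging. The integration variable ranges over a set of measure at most $N^{-2}$. Hence $\|(1-\Pi)A_-v^0\|_{-1}\lesssim\|v^0\|_\parallel$.

Finally, our choice of scales gives $\sigma_N\ell^{-2}=\ell^{-1}(N\ell)^{-1/2}=\lambda$. Therefore
\[
\big(\lambda+\sigma_N|\xi|^2-\Pi A_+-\Pi A_-\big)v^0=\lambda\,\jmath(1-\mathcal L)w^N=\lambda\,\jmath h-\Pi A_+\jmath w^N_K ,
\]
where $w_K^N$ is the component of degree $K$. By \eqref{c4} and Lemma \ref{oneD}, the last term has $\|\cdot\|_{-1}$ norm $\lesssim\sqrt H\,e^{-\varepsilon K^{1/4}}\sqrt\lambda$. This is negligible because $K^{1/4}\ge(\log H)^{5/4}$. \qed

\section{Identification of the limit point}\label{sec:limit}

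Put $\iota_N=I\circ\jmath$, a contraction from $\mathcal F$ to $L^2(\nu)$ which preserves expectations.

\subsection{Resolvent and semigroup}

Let $h\in\mathcal F_0$ and let $v$ be given by Proposition \ref{corrector}. By Proposition \ref{transfer}, there are $\varepsilon_N\to0$ such that, for all bounded local $f$,
\[
\big|\langle(\lambda-\mathcal L_N^*)f,F(v)\rangle-\lambda\langle f,F(\jmath h)\rangle\big|\le\varepsilon_N\sqrt\lambda\,\|f\|_1 .
\]
Given $z\in L^2(\nu)$, let $f$ tend to $(\lambda-\mathcal L_N^*)^{-1}z$ in the graph norm. Then $\|f\|_1^2=\langle f,(\lambda-\mathcal L_N^*)f\rangle$ has a limit of at most $\|z\|^2/\lambda$. As $z$ is arbitrary,
\[
\|F(v)-(1-\tau\mathcal L_N)^{-1}F(\jmath h)\|\le\varepsilon_N .
\]
Lemma \ref{trace} gives $\|F(\phi)-I(\phi)\|\lesssim\delta\|\phi\|$ for admissible $\phi$. It follows that
\[
\|(1-\tau\mathcal L_N)^{-1}\iota_Nh-\iota_NRh\|\to0 .
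\]
All operators here are contractions, so this extends to every $h\in\mathcal F$, real or complex. The Trotter-Kato theorem for varying spaces \cite[Chapter 1, Theorem 6.1]{EK} now gives
\begin{equation}\label{semigroup}
\|e^{t\tau\mathcal L_N}\iota_Nh-\iota_N\mathcal P_th\|\to0\qquad(h\in\mathcal F,\ t\ge0).
\end{equation}

\subsection{Finite-dimensional distributions}

By stationarity and approximation in $L^2$, it suffices to consider real $\varphi\in\mathcal S(\R)$ with compactly supported Fourier transform. Put $c_x=(N\ell)^{-1/2}\varphi(x_1/\ell)$ and $X(\varphi)=\sum_xc_x\omega_x$. For large $N$, Poisson summation gives $\sum_xc_x^2=\|\varphi\|_{L^2}^2$ and
\[
\iota_Ne^{\ii u(\varphi)}=e^{-\|\varphi\|_{L^2}^2/2}\prod_x(1+\ii c_x\omega_x).
\]
We have $E[(1+\ii c_x\omega_x)e^{-\ii c_x\omega_x}]=1+c_x^2/2+O(|c_x|^3)$ and $\sum_x|c_x|^3\to0$. The inner product of $\iota_Ne^{\ii u(\varphi)}$ with $e^{\ii X(\varphi)}$ therefore tends to $1$. Both have norm at most $1$, so their difference tends to zero. Such exponentials are closed under products and span a dense subspace of $\mathcal F$. Hence
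\begin{equation}\label{mult}
\|e^{\ii X(\varphi)}\iota_Nh-\iota_N(e^{\ii u(\varphi)}h)\|\to0\qquad(h\in\mathcal F).
\end{equation}

Let $m(t)=\lfloor\Phi'\tau t\rfloor$ and $\hat\eta_x(t)=\eta_{x+m(t)e_1}(\tau t)$. Then $X^N_t(\varphi)$ differs from $X(\varphi)$ evaluated at $\hat\eta(t)$ by $o(1)$ in $L^2$. The process $\hat\eta$ is Markov with marginals $\nu$. Its transition operator from time $s$ to time $t$ is
\[
\theta^{m(s)-m(t)}e^{(t-s)\tau L}=e^{(t-s)\tau\mathcal L_N}e^{rT}\qquad\text{for some }|r|\le1 .
\]
For $h\in\mathcal F_0$ we have $\|T\iota_Nh\|=O(1/\ell)$. Hence $\|(e^{rT}-1)\iota_Nh\|\to0$ for all $h\in\mathcal F$, and \eqref{semigroup} holds for these transition operators.

Order the times, and apply \eqref{mult} and \eqref{semigroup} alternately, starting from the last time. This shows that the expectation of $\prod_je^{\ii X^N_{t_j}(\varphi_j)}$ converges to that of $\prod_je^{\ii u_{t_j}(\varphi_j)}$. Theorem \ref{main} follows. \qed

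\begin{proof}[Proof of Corollary \ref{cor}]
For exclusion, the covariance of $\omega_x(t)$ and $\omega_0(0)$ is the probability that the second-class particle is at $x$ at time $t$. With $Z_N=(Y(\tau t)-\Phi'\tau t)/\ell$, the covariance of $X^N_t(\varphi)$ and $X^N_0(\psi)$ is therefore the mean of $\int\varphi(Z_N+y)\psi(y)dy$, up to $o(1)$. Fourth moments of the fields are bounded, so by Theorem \ref{main} this covariance converges to $\iint\varphi(z+y)\psi(y)\,dy\,\Sigma_t(dz)$. These convolutions span a dense subspace of $C_0(\R)$, and $\Sigma_t$ is a probability measure. The claim follows.
\end{proof}

\section{Proof of Proposition \ref{transfer}}\label{sec:transfer}

We take the kernels $f_n$ from Theorem \ref{BG2} and may assume that $\phi$ has a single degree $n\ge1$. The difference in \eqref{tr1} consists of $\langle f_n,\phi\rangle$ restricted to tuples with a repeated entry, and of the pairing of $\check\phi$ with $f^Q$. Lemma \ref{trace} and Theorem \ref{BG2} bound both terms, which proves \eqref{tr1}.

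Call a quantity \emph{negligible} if it is bounded by the right side of \eqref{tr2}. Let $\Theta=\ii\sum_j\xi_j$. We have $\theta F(\phi)=F(e^\Theta\phi)$ and $|\Theta|<\pi$ on the support of $\phi$, so $TF(\phi)=F(\Theta\phi)$. By \eqref{tr1}, it remains to show that
\begin{equation}\label{goal}
\langle L^*f,F(\phi)\rangle=\big\langle f_n,(\Phi'\Theta-\sigma_\perp|\zeta|^2)\phi\big\rangle+\langle f_{n+1},A_+\phi\rangle+\langle f_{n-1},A_-\phi\rangle+\text{negligible}.
\end{equation}
The exact identities below are derived for finitely supported $\phi$. They extend by continuity because $f$ is local.

\subsection{Zero-range process}

Let $\mathsf P$ be the generator of the random walk with rates $\mathsf p$, acting on the variable $x$. Its symbol is $\ii\xi-a\zeta^2+O(\xi^2+\zeta^4)$. Using $g(m+1)\nu(m+1)=\Phi\nu(m)$, then $f(\eta+\one_x)=f+D_xf$ and $\sum_x\mathsf PD_xF=0$, we obtain
\begin{equation}\label{weak}
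\langle L^*f,F(\phi)\rangle=\Phi\sum_xE\big[D_xf\;\mathsf PD_xF(\phi)\big].
\end{equation}
The operator $D_x$ acts on at most one factor of a product over distinct sites. By \eqref{DQ},
\begin{equation}\label{DF}
\sqrt\chi\,D_xF(\phi)=F(\phi(x,\cdot))+\frac c2\,I(\check\phi(x,\cdot))+r_x .
\end{equation}
Indeed, differentiating $I(\phi)$ gives the tuples of $I(\phi(x,\cdot))$ that avoid $x$, and the term $2\omega_x$ from $D_xQ_x$ supplies those that contain $x$. The remainder $r_x$ subtracts the tuples containing $x$ from the second term and from the $Q$-part of the first. Its coefficients are values of $\check\phi$ on $\Delta$. By orthogonality and \eqref{smalltr},
\[
\sum_x\|r_x\|^2\lesssim\delta^2H\|\phi\|_1^2 .
\]
In the contribution of $r_x$ to \eqref{weak}, move $\mathsf P$ onto $D_xf$. Lemma \ref{IBP}(ii) then shows that this contribution is negligible.

The $Q$-part of the first term in \eqref{DF} pairs $d^Q$ with values of $\mathsf P\phi$ on $\Delta$. It is negligible by Theorem \ref{BG2} and \eqref{smalltr}. What remains of \eqref{weak} is
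\begin{equation}\label{two}
\frac{\chi^{-1/2}}{(n-1)!}\sum_{x\in G,\;y\in G^{n-1}_{\ne}}d(x;y)\,\mathsf P\phi(x,y)
+\frac{c\,\chi^{-1/2}}{2(n-2)!}\sum_{x\in G,\;y\in G^{n-2}_{\ne}}d(x;y)\,\mathsf P\check\phi(x,y).
\end{equation}

Insert \eqref{BG} into the first sum. The error is negligible because $\|\mathsf P\phi\|\lesssim\|\phi\|_\parallel+\delta\|\phi\|_1$. We may then extend the sum to all $y$. The added terms pair $(\mathsf P\phi)\one_\Delta$ with traces of $f_n$ and $f_{n+1}$, and are negligible by Lemma \ref{trace}. In the term with $f_n$, replace $\mathsf P$ by $\ii\xi-a\zeta^2$, at the cost $\|f_n\|_1(\|\phi\|_\parallel+\delta\|\phi\|_1)$. Since $a\Phi'=\sigma_\perp$, this gives the first term of \eqref{goal}. In the term with $f_{n+1}$, replace $\mathsf P$ by $\partial$, at the cost $\sqrt H\|f\|_1\cdot\delta\|\phi\|_1$. By \eqref{Areal}, this gives the second term of \eqref{goal}.

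In the second sum of \eqref{two}, $\|\mathsf P\check\phi\|\lesssim\delta\sqrt H\|\phi\|_1$ by \eqref{smalltr}. By \eqref{BG} and Lemma \ref{trace}, we may thus replace $d$ by $\sqrt\chi\,\Phi'f_{n-1}$ and extend the sum to all $y$. Replacing $\mathsf P$ by $\partial$ costs $\|\nabla f_{n-1}\|\,\|\nabla\check\phi\|$, which is negligible. Since $c\,\Phi'/2=\kappa$, we obtain the third term of \eqref{goal}.

\subsection{Exclusion process}

Here $F=I$, $\kappa=-\sqrt\chi$, $\Phi'=1-2\rho$ and $\sigma_\perp=a$. A jump from $x$ to $x'$ contributes to $LI(\phi)$ the quantity
\[
\frac{\mathsf p(x'-x)}{(n-1)!}\Big(-\kappa+(1-\rho)\omega_x-\rho\,\omega_{x'}+\kappa\,\omega_x\omega_{x'}\Big)\sum_y\big(\phi(x',y)-\phi(x,y)\big)\omega_y ,
\]
where $y\in G^{n-1}_{\ne}$ avoids $x$ and $x'$. We pair this with $f$ and sum over the jumps.

For a transverse bond the two directions combine, and the bracket becomes $\omega_x-\omega_{x'}$. The result pairs the transverse gradients of $f_n$ and $\phi$. Removing the restriction on $y$ is negligible by \eqref{smalltr}, and we obtain $-\sigma_\perp\langle f_n,|\zeta|^2\phi\rangle$ up to a negligible error.

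Now let $x'=x+e_1$. By the gradient bound in Theorem \ref{BG2},
\[
(1-\rho)f_n(x,y)-\rho f_n(x',y)\approx\Phi'f_n(x,y),\qquad f_{n+1}(x,x',y)\approx f_{n+1}(x,x,y).
\]
These kernels are paired with $\phi(x',y)-\phi(x,y)$, whose norm is at most $\|\phi\|_\parallel$. As in the zero-range case, we remove the restriction on $y$ and replace the difference by $\partial\phi$. This yields $\Phi'\langle f_n,\Theta\phi\rangle+\langle f_{n+1},A_+\phi\rangle$.

For the constant $-\kappa$, the sum over $x$ telescopes between the entries of $y$. Its contribution is exactly
\[
-\frac\kappa{(n-2)!}\sum_x\sum_y\phi(x,x',y)\big(f_{n-1}(x',y)-f_{n-1}(x,y)\big),
\]
where now $y\in G^{n-2}_{\ne}$ avoids $x$ and $x'$. By \eqref{smalltr}, replacing $\phi(x,x',y)$ by $\check\phi(x,y)$ and removing the restriction on $y$ are both negligible. Sum by parts in $x$ and replace the difference of $\check\phi$ by $\partial\check\phi$. The result is $\langle f_{n-1},A_-\phi\rangle$ up to a negligible error. This proves \eqref{goal}, and hence Proposition \ref{transfer}. \qed

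\end{document}
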